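\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}
\nc{\LS}{\on{LS}}
\nc{\QCoh}{\on{QCoh}}
\nc{\IndCoh}{\on{IndCoh}}
\nc{\Dmod}{\on{D-mod}}
\nc{\Rep}{\on{Rep}}
\nc{\Vect}{\on{Vect}}
\nc{\Hom}{\on{Hom}}
\nc{\Spec}{\on{Spec}}
\nc{\Aut}{\on{Aut}}
\nc{\Ran}{{\on{Ran}}}
\nc{\Nilp}{{\on{Nilp}}}
\nc{\irred}{{\on{irred}}}
\nc{\CdR}{\on{C}_{\on{dR}}}
\nc{\Gspec}{\Gamma^{\on{spec}}}
\nc{\cG}{{\check G}}
\nc{\cGamma}{{\check\Gamma}}
\nc{\BL}{{\mathbb L}}
\nc{\bD}{{\mathbf D}}
\nc{\bT}{{\mathbf T}}
\nc{\sL}{{\mathsf L}}
\nc{\sfc}{{\mathsf c}}
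\nc{\CA}{{\mathcal A}}
\nc{\CC}{{\mathcal C}}
\nc{\CE}{{\mathcal E}}
\nc{\CF}{{\mathcal F}}
\nc{\CL}{{\mathcal L}}
\nc{\CM}{{\mathcal M}}
\nc{\CO}{{\mathcal O}}
\nc{\CP}{{\mathcal P}}
\nc{\CU}{{\mathcal U}}
\nc{\CW}{{\mathcal W}}

\begin{document}

\title[A short proof of the multiplicity one theorem]{The geometric Langlands conjecture:\\ a short proof of the multiplicity one theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The geometric Langlands conjecture (GLC) was proved in the five papers \cite{GLC1,GLC2,GLC3,GLC4,GLC5}. The first four construct a functor
$$\BL_G:\Dmod_{\frac12}(\Bun_G)\to \IndCoh_\Nilp(\LS_\cG)$$
and reduce GLC to a multiplicity one statement for Hecke eigensheaves. That statement is the subject of the fifth paper, by Gaitsgory and Raskin.

\medskip

Here we give a shorter argument for this last step, which uses no result of \cite{GLC5}. It yields their theorem with no restriction on the group or on the genus.

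\begin{mainthm}
Let $X$ be a smooth projective connected curve and $G$ a connected reductive group, over an algebraically closed field $k$ of characteristic $0$. Then $\BL_G$ is an equivalence.
\end{mainthm}

\ssec{Where do the first four papers leave us?}

\sssec{}

One argues by induction, assuming GLC for the proper Levi subgroups of $G$. The monad defined by $\BL_G$ and its left adjoint is then given by an algebra $\CA_G\in\QCoh(\LS_\cG)$, and GLC is equivalent to the invertibility of its unit
$$u_G:\CO_{\LS_\cG}\to\CA_G.$$

The map $u_G$ is invertible along the locus of reducible local systems. On the complementary open substack $\jmath:\LS_\cG^\irred\hookrightarrow\LS_\cG$, the algebra $\CA_G$ is a vector bundle, provided that $G$ is semi-simple. What remains is to show that its rank is $1$.

\sssec{}

In \cite{GLC5} the rank is found by a global argument. The bundle $\jmath^*\CA_G$ has a connection with finite monodromy. The authors compute the fundamental group of $\LS_\cG^\irred$, conclude that $\jmath^*\CA_G$ is a sum of torsion line bundles, and count the summands by computing endomorphisms of the Poincar\'e sheaf.

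\medskip

When $G$ has a center, they must also match the action of $\Bun_{Z_G}$ with the spectral action. For this they develop a 2-categorical Fourier-Mukai transform and a gerbe-twisted form of the spectral action.

\medskip

For classical groups there is a second route, through the contractibility of the space of generic opers \cite{BKS,GLC4}. We know of no earlier alternative to \cite{GLC5} that covers all groups.

\ssec{What do we do instead?}

\sssec{}

Our argument is local on $\LS_\cG$. It rests on one new fact (Theorem \ref{t:connective}):

\medskip

\centerline{\emph{The complex $\CA_G$ has no cohomology sheaves in positive degrees.}}

\sssec{}

To see why this helps, let $\CC_G$ be the cone of $u_G$. It also has no cohomology in positive degrees. On the other hand, $\CC_G$ is the derived direct image of its restriction to $\LS_\cG^\irred$, and this restriction is a vector bundle of rank $n-1$ wherever $\CA_G$ has rank $n\geq1$.

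\medskip

A non-zero vector bundle always has higher direct images across a boundary of codimension $\geq2$. Hence $n>1$ is impossible on a component of $\LS_\cG^\irred$ with such a boundary. If $\cG$ is simple and not of type $A$, every component has one. Type $A$ is the case in which generic opers are easy to describe, and it was settled in \cite{GLC4}.

\sssec{}

The bound on $\CA_G$ has the following origin. For an affine scheme $S$ over $\LS_\cG$, consider the Whittaker coefficient as a functor on $S$-families of tempered Hecke eigensheaves. Its value on the object that corepresents it is $\Gamma(S,\CA_G)$. Such a value lies in degrees $\leq0$ as soon as the functor is t-exact.

\medskip

When $S$ is the spectrum of a field, t-exactness is a theorem of F\ae{}rgeman and Raskin \cite{FR}, which already enters the construction of $\BL_G$. We extend it to Noetherian $S$.

\ssec{What becomes of the center?}

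The argument above does not see the center of $G$. The center appears only when we pass from simply-connected groups to all reductive groups. At that point GLC is known for the covering group, so central translations are automatically given by \emph{some} invertible objects on the spectral side. A count of ranks and of connected components finishes the proof, and we never have to identify these objects.

\ssec{What is borrowed?}

\sssec{}

We do not simplify \cite{GLC1,GLC2,GLC3,GLC4}, and, as in \cite{GLC5}, type $A$ and low genus are treated separately. We follow \cite{GLC5} in handling these cases, in reducing to simply-connected groups, and in bounding the codimension of the reducible locus. Our proof of the reduction is different, and a cruder dimension estimate is enough for us.

\sssec{}

The closest antecedent of our exactness theorem is \cite{FR}, where it is observed that the restricted tempered Langlands functor is t-exact; see also \cite{NT} for the Betti setting. The use of affine Whittaker stacks in Sect.~\ref{ss:right} comes from \cite{FR}. Testing cohomological bounds at field-valued points, as we do in Sect.~\ref{ss:left}, is a device from \cite[Sect.~2]{GLC1}. The monad in Sect.~\ref{ss:tstr} is Beilinson's spectral projector. The local cohomology argument is the classical one showing that the complement of an affine open subset has codimension one.

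\ssec{Contents}

\sssec{}

In Sect.~\ref{s:inputs} we state the results that we quote. In Sect.~\ref{s:reduction} we reduce the Main Theorem to almost simple simply-connected groups. In Sect.~\ref{s:core} we treat these groups, assuming two statements, which are proved in Sects.~\ref{s:families} and \ref{s:boundary}.

\sssec{Conventions}

All categories and functors are derived. An object is \emph{connective} if it lies in cohomological degrees $\leq0$. We write $g$ for the genus of $X$ and $Z_G$ for the center of $G$. All constructions commute with extension of the ground field, and a subscript $K$ denotes base change to a field $K\supset k$. Numbered references to preprints follow their arXiv versions.

\section{Summary of the results that we quote} \label{s:inputs}

\ssec{The Langlands functor}

\sssec{}

Write $\bD_G:=\Dmod_{\frac12}(\Bun_G)$, with its perverse t-structure. We fix a square root of the canonical bundle $\omega_X$. It identifies $\bD_G$ with the category of untwisted D-modules \cite[Sect.~1.1]{GLC1}. This identification is pulled back from the adjoint group, so it respects isogenies and central translations.

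\sssec{} \label{sss:Ran}

An object $V\in\Rep(\cG)_\Ran$ is a compatible family of objects $V_I\in\Rep(\cG)_{X^I}$, indexed by non-empty finite sets $I$. It acts on $\CF\in\bD_G$ by
\begin{equation} \label{e:Ran}
V\star\CF=\underset{I}{\on{colim}}\ \CdR\bigl(X^I,H_{V_I}(\CF)\bigr),\qquad H_{V_I}(\CF)\in\Dmod(X^I)\otimes\bD_G.
\end{equation}

Let $y\in X^I(K)$, and let $x_1,\dots,x_m$ be its distinct coordinates. The $!$-fiber $V_y$ is a complex of representations of $\cG_K^m$. The $!$-fiber of $H_{V_I}(\CF)$ at $y$ is obtained from $\CF_K$ by the Hecke functor at $x_1,\dots,x_m$ attached to $V_y$.

\sssec{} \label{sss:spectral}

This action factors through a monoidal functor $\Rep(\cG)_\Ran\to\QCoh(\LS_\cG)$, see \cite[Sect.~1.2]{GLC1}. We denote the resulting \emph{spectral action} by $\otimes$. The right adjoint $\Gspec$ of that functor is fully faithful \cite[Proposition 1.1.4]{GLC4}, so
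\begin{equation} \label{e:spectral}
\CM\otimes\CF\simeq\Gspec(\CM)\star\CF,\qquad \CM\in\QCoh(\LS_\cG).
\end{equation}
The fiber $\Gspec(\CM)_y$ is the direct image of $\CM_K$ along the map $\LS_{\cG,K}\to\on{pt}/\cG^m_K$ of evaluation at $x_1,\dots,x_m$, see \cite[Sect.~17.6]{GLC2}.

\medskip

The stack $\LS_\cG$ is quasi-compact with affine diagonal, and $\QCoh(\LS_\cG)$ is rigid. In particular, a continuous adjoint of a $\QCoh(\LS_\cG)$-linear functor is again linear.

\sssec{}

Fix a point $x\in X$ and a Borel subgroup $B\subset G$ with Cartan quotient $T$. For a dominant coweight $\lambda$, let $Y_\lambda$ be the smooth stack of $B$-bundles whose induced $T$-bundle is identified with $\rho(\omega_X)(-\lambda\cdot x)$. It has a projection $p:Y_\lambda\to\Bun_G$ and a Whittaker character $\psi:Y_\lambda\to\mathbb A^1$. Set
\begin{equation} \label{e:coeff}
\sfc_\lambda(\CF):=\CdR\bigl(Y_\lambda,\,p^!\CF\overset{!}\otimes\psi^!\exp\bigr)[\dim\Bun_G-\dim Y_\lambda],\qquad \sfc:=\sfc_0,
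\end{equation}
where the $!$-fibers of $\exp$ are placed in degree $0$. In the notation of \cite[Sect.~5]{FR}, this is $\on{coeff}_{\lambda\cdot x}[\dim\Bun_G]$.

\medskip

The geometric Casselman-Shalika formula of \cite{FGV}, in the form given in \cite[Sect.~5]{FR}, reads
\begin{equation} \label{e:CS}
\sfc_\lambda(\CF)\simeq\sfc(\CE_\lambda\otimes\CF).
\end{equation}
Here $\CE_\lambda$ is the tautological vector bundle on $\LS_\cG$ attached to $x$ and to the irreducible representation of $\cG$ indexed by $\lambda$.

\sssec{}

The functor $\sfc$ is corepresented by a compact object $\CP_G\in\bD_G$, a shift of the vacuum Poincar\'e sheaf. It is supported on one connected component of $\Bun_G$. Let
$$\sL_G:\bD_G\to\QCoh(\LS_\cG)$$
be the right adjoint of $\CM\mapsto\CM\otimes\CP_G$. It is continuous and $\QCoh(\LS_\cG)$-linear, and $\Gamma(\LS_\cG,\sL_G(-))\simeq\sfc$.

\medskip

Up to a shift, which we absorb into $\BL_G$, we have $\sL_G\simeq\Psi\circ\BL_G$, where $\Psi:\IndCoh_\Nilp(\LS_\cG)\to\QCoh(\LS_\cG)$ is the quotient functor \cite[Sects.~1.4 and 1.6]{GLC1}. The algebra from the Introduction is
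$$\CA_G=\sL_G(\CP_G).$$
As before, $u_G$ is its unit and $\CC_G$ is the cone of $u_G$.

\ssec{The algebra \texorpdfstring{$\CA_G$}{AG}}

For a torus, $\BL_G$ is the Fourier transform of Laumon and Rothstein \cite{La,Ro}, and so is an equivalence. For other groups we have:

\begin{thm}[\cite{GLC3,GLC4}] \label{t:inputs}
Assume GLC for all proper Levi subgroups of $G$.

\smallskip

\noindent{\em(a)} The functor $\BL_G$ is an equivalence if and only if $u_G$ is an isomorphism.

\smallskip

\noindent{\em(b)} The map $\CC_G\to\jmath_*\jmath^*\CC_G$ is an isomorphism.

\smallskip

\noindent{\em(c)} If $G$ is semi-simple, then $\jmath^*\CA_G$ is a vector bundle of finite rank, placed in degree $0$.

\smallskip

\noindent{\em(d)} If $G=SL_n$, then $u_G$ is an isomorphism.
\end{thm}

Point (a) combines \cite[Theorems 16.1.2 and 16.4.2]{GLC3} with \cite[Theorem 1.6.2]{GLC4}. Point (b) is \cite[Theorem 17.1.2 and Sect.~17.3.3]{GLC3}, and (c) is \cite[Theorem 3.1.8]{GLC4}.

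\medskip

Point (d) is the easy case of \cite[Corollary 4.5.5 and Theorem 4.5.11]{GLC4}. We recall the reason. The fiber of $\CA_G$ at an irreducible $\sigma$ is the homology of the space of generic oper structures on $\sigma$. Every non-zero vector of an irreducible connection over $k(X)$ is cyclic. So for $\cG=PGL_n$ this is the space of rational maps from $X$ to $\mathbb P^{n-1}$, which has the homology of a point \cite{Ga}.

\ssec{The exactness theorems of F\ae{}rgeman and Raskin}

\sssec{}

The derived Hecke action at a point of $X$ defines a subcategory of \emph{anti-tempered} objects in $\bD_G$. Let $q:\bD_G\to\bT_G$ be the quotient by this subcategory. The functor $q$ has a fully faithful left adjoint.

\begin{thm}[{\cite[Theorems B, E and D]{FR}}] \label{t:FR} \hfill

\smallskip

\noindent{\em(a)} The anti-tempered subcategory is the kernel of $\sL_G$.

\smallskip

\noindent{\em(b)} There is a t-structure on $\bT_G$ for which $q$ is t-exact. The Hecke functor attached to a point of $X$ and an object of $\Rep(\cG)^\heartsuit$ is t-exact on $\bT_G$.

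\smallskip

\noindent{\em(c)} The functor $\sfc$ is t-exact on the subcategory $\bD_{G,\Nilp}\subset\bD_G$ of objects with nilpotent singular support.
\end{thm}

By (a), the spectral action and the functors $\sL_G$ and $\sfc$ descend to $\bT_G$. The t-structure on $\bT_G$ inherits from $\bD_G$ its compatibility with filtered colimits.

\sssec{} \label{sss:nilp}

The theorem also applies to $X_K$ for any field $K\supset k$. The forgetful functor $\bT_{G,K}\to\bT_G$ is t-exact and conservative.

\medskip

We will combine point (c) with the theorem of \cite[Sects.~14.4--14.5]{AGKRRV} that, for $K$ algebraically closed and $\sigma\in\LS_\cG(K)$, every Hecke eigensheaf on $\Bun_{G,K}$ with eigenvalue $\sigma$ has nilpotent singular support.

\ssec{The stack of local systems}

\sssec{} \label{sss:RH}

Statements about connected components, dimensions and reducibility may be checked over $\mathbb C$, by the Lefschetz principle. There the Riemann-Hilbert correspondence identifies $\LS_\cG$ analytically with $\Hom(\pi_1(X),\cG)/\cG$, see \cite[Sect.~7]{Si}. We use two classical facts.

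\begin{thm} \label{t:LS} \hfill

\smallskip

\noindent{\em(a)} If $g\geq1$, the number of connected components of $\LS_\cG$ is $|\pi_1([\cG,\cG])|=|\pi_0(Z_G)|$.

\smallskip

\noindent{\em(b)} If $g\geq2$ and $G$ is semi-simple, then $\LS_\cG$ is a classical stack of pure dimension $(2g-2)\dim G$.
\end{thm}

For $g\geq2$, point (a) is due to Li \cite{Li}, and to Ho and Liu \cite[Appendix]{LR} for reductive groups. For $g=1$ it follows from the case of compact groups \cite{HL} and the retraction theorem of \cite{PS}. Point (b) is \cite[Proposition 2.11.2]{BD}.

\section{Reduction to almost simple simply-connected groups} \label{s:reduction}

\ssec{The induction}

We will deduce the Main Theorem from the following two statements.

\begin{thm} \label{t:simple}
Let $g\geq1$, and let $G$ be almost simple and simply-connected. If GLC holds for the proper Levi subgroups of $G$, then $u_G$ is an isomorphism.
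\end{thm}

\begin{prop} \label{p:isogeny}
Let $g\geq1$, and let $\phi:G_1\to G$ be an isogeny of connected reductive groups. If $\BL_{G_1}$ is an equivalence, then $u_G$ is an isomorphism.
\end{prop}

The proposition is proved in Sect.~\ref{ss:isogeny}, and the theorem in Sect.~\ref{s:core}.

\sssec{Proof of the Main Theorem}

We use induction on the semi-simple rank, starting with tori. Let $G$ have positive semi-simple rank. By Theorem \ref{t:inputs}(a), it suffices to show that $u_G$ is an isomorphism. If $g=0$, every local system is reducible, and this follows from Theorem \ref{t:inputs}(b).

\medskip

Let $g\geq1$. Choose an isogeny $G_1\to G$, where $G_1$ is a product of a torus and of almost simple simply-connected groups. The induction hypothesis covers the proper Levi subgroups of $G_1$ and of its factors. The Poincar\'e sheaf and the spectral action are compatible with products, so $\CA_{G_1}$ is the external product of the algebras attached to the factors.

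\medskip

By Theorem \ref{t:simple} and the case of tori, $u_{G_1}$ is an isomorphism. Hence $\BL_{G_1}$ is an equivalence by Theorem \ref{t:inputs}(a), and Proposition \ref{p:isogeny} applies.

\qed[Main Theorem]

\ssec{Proof of Proposition \ref{p:isogeny}} \label{ss:isogeny}

\sssec{}

Let $\Gamma$ be the kernel of $\phi$, and $\cGamma$ the kernel of the dual isogeny $\cG\to\cG_1$. The groups $H^1(X,\Gamma)$ and $H^1(X,\cGamma)$ have the same order $m=|\Gamma|^{2g}$. The induced maps
$$\phi:\Bun_{G_1}\to\Bun_G\qquad\text{and}\qquad f:\LS_\cG\to\LS_{\cG_1}$$
are torsors, over unions of connected components, for the group stacks $H^1(X,\Gamma)\times\on{pt}/\Gamma$ and $H^1(X,\cGamma)\times\on{pt}/\cGamma$. In particular, $\phi_*$ is left adjoint to $\phi^!$. Base change gives
\begin{equation} \label{e:pull push}
\phi^!\phi_*\CF\simeq\bigoplus_{\tau\in H^1(X,\Gamma)}t_\tau^!(\CF^\Gamma),\qquad
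f^*f_*\CM\simeq\bigoplus_{\eta\in H^1(X,\cGamma)}t_\eta^*(\CM^\cGamma).
\end{equation}
Here $t_\tau$ and $t_\eta$ are the translations. The superscripts denote the direct summands on which the central automorphisms coming from $\Gamma$ and $\cGamma$ act trivially.

\sssec{}

The Satake functor takes restriction along $\cG\to\cG_1$ to direct image along the closed embedding of affine Grassmannians $\on{Gr}_{G_1}\to\on{Gr}_G$. Hence $\phi^!$ commutes with the action of $\Rep(\cG_1)_\Ran$. By Sect.~\ref{sss:spectral}, both $\phi^!$ and $\phi_*$ are then $\QCoh(\LS_{\cG_1})$-linear.

\medskip

The two groups have the same stack $Y_0$, so $\phi_*\CP_{G_1}\simeq\CP_G$. Therefore $\phi_*(\CM\otimes\CP_{G_1})\simeq f^*\CM\otimes\CP_G$, functorially in $\CM$. Passing to right adjoints gives $\sL_{G_1}\circ\phi^!\simeq f_*\circ\sL_G$. In particular,
\begin{equation} \label{e:push A}
f_*\CA_G\simeq\sL_{G_1}(\phi^!\phi_*\CP_{G_1}).
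\end{equation}

\sssec{Step 1: central characters} \label{sss:central}

The group $\pi_0(Z_{G_1})$ acts on the identity functor of $\bD_{G_1}$. Decompose
$$\bD_{G_1}=\bigoplus_\alpha\bD_\alpha,\qquad\CP_{G_1}=\bigoplus_\alpha\CP_\alpha$$
according to its characters. Hecke functors commute with the action of $\Bun_{Z_{G_1}}$, so the spectral action preserves each $\bD_\alpha$.

\medskip

By assumption $\sL_{G_1}(\CP_{G_1})\simeq\CO$. Hence $\sL_{G_1}(\CP_\alpha)\simeq\CO_{\CW_\alpha}$ for a partition of $\LS_{\cG_1}$ into open and closed substacks $\CW_\alpha$. We claim that \emph{no $\CW_\alpha$ is empty}.

\medskip

Since $g\geq1$, there is a non-split extension $E$ of $\CO_X$ by $\CO_X$. The bundle $\on{Sym}^jE$ is filtered by copies of $\CO_X$, and any two consecutive copies form a non-split extension. So its only global sections are those of the first copy. Let $E_1$ be the $G_1$-bundle induced from $E$ by a principal homomorphism $SL_2\to G_1$. Decomposing the adjoint bundle of $E_1$ into symmetric powers of $E$, we see that $\Aut(E_1)^0$ is the product of $Z_{G_1}^0$ and a unipotent group.

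\medskip

Thus $\pi_0(Z_{G_1})$ embeds into $\pi_0(\Aut(E_1))$, and the latter group has a non-zero representation on which the former acts by $\alpha$. Its direct image from $\on{pt}/\Aut(E_1)$ is a non-zero object of $\bD_\alpha$.

\medskip

As $\bD_{G_1}$ is compactly generated, $\bD_\alpha$ contains a compact object $\CF\neq0$. The equivalence $\BL_{G_1}$ sends $\CF$ to a non-zero coherent complex, so $\CM:=\sL_{G_1}(\CF)\neq0$. Then
$$\Hom(\CM\otimes\CP_\alpha,\CF)=\Hom(\CM\otimes\CP_{G_1},\CF)=\Hom(\CM,\CM)\neq0.$$
So $\CP_\alpha\neq0$, and $H^0(\CW_\alpha,\CO)=\Hom(\CP_{G_1},\CP_\alpha)\neq0$. This proves the claim.

\sssec{Step 2: counting components}

The translation $t_\tau^!$ commutes with the derived Hecke action. It therefore induces a $\QCoh(\LS_{\cG_1})$-linear autoequivalence of $\bT_{G_1}$. By our assumption and Theorem \ref{t:FR}(a), $\sL_{G_1}$ identifies $\bT_{G_1}$ with $\QCoh(\LS_{\cG_1})$. So this autoequivalence is the tensor product with an invertible object $\CL_\tau$.

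\medskip

Now \eqref{e:pull push} and \eqref{e:push A} give
\begin{equation} \label{e:sum of lines}
f_*\CA_G\simeq\bigoplus_{\tau}\CL_\tau\otimes\CO_\CW,\qquad\text{where }\CW:=\bigsqcup_{\alpha|_\Gamma=1}\CW_\alpha.
\end{equation}
The characters $\alpha$ that are trivial on $\Gamma$ are the characters of $\pi_0(Z_G)$. By Step 1, $\CW$ has at least $|\pi_0(Z_G)|$ connected components. By \eqref{e:sum of lines}, each of them meets the image of $f$.

\medskip

But $\LS_\cG$ has only $|\pi_0(Z_G)|$ components, by Theorem \ref{t:LS}(a). Hence $f$ takes values in $\CW$ and is injective on $\pi_0$. In particular, each $t_\eta$ preserves every connected component of $\LS_\cG$.

\sssec{Step 3: counting ranks}

Suppose that $Z_\cG$ acts on $\CM\in\QCoh(\LS_\cG)$ by a non-trivial character. By \eqref{e:spectral}, $\CM\otimes\CP_G$ is built from Hecke transforms of $\CP_G$ with that total central character. So it is supported on a different component of $\Bun_G$ from $\CP_G$, and
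$$\Hom(\CM,\CA_G)=\Hom(\CM\otimes\CP_G,\CP_G)=0.$$
It follows that $Z_\cG$, and hence $\cGamma$, acts trivially on $\CA_G$.

\medskip

Applying $f^*$ to \eqref{e:sum of lines} and using \eqref{e:pull push}, we obtain
$$\bigoplus_\eta t_\eta^*\CA_G\simeq\bigoplus_\tau f^*\CL_\tau,$$
with $m$ summands on each side. Thus $\CA_G$ is perfect. Let $r(\sigma)$ be the total dimension of the cohomology of its fiber at $\sigma$. The functions $r\circ t_\eta$ are upper semi-continuous and their sum is the constant $m$, so they are locally constant. By Step 2 they are all equal, whence $r=1$.

\medskip

The unit of a one-dimensional algebra is an isomorphism. So $\CC_G$ is a perfect complex whose fibers vanish, and $\CC_G=0$.

\qed[Proposition \ref{p:isogeny}]

\section{The main argument} \label{s:core}

\ssec{Two ingredients}

The following statements will be proved in Sects.~\ref{s:families} and \ref{s:boundary}, respectively. Neither uses the induction hypothesis.

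\begin{thm} \label{t:connective}
For any $G$ and $X$, the object $\CA_G\in\QCoh(\LS_\cG)$ is connective.
\end{thm}

\begin{prop} \label{p:boundary}
Let $\cG$ be simple, adjoint, and not of type $A$.

\smallskip

\noindent{\em(a)} If $g=1$, every $\cG$-local system is reducible.

\smallskip

\noindent{\em(b)} If $g\geq2$, every connected component of $\LS_\cG$ contains a reducible local system.

\smallskip

\noindent{\em(c)} If $g\geq2$, the reducible locus has codimension $\geq2$ in $\LS_\cG$.
\end{prop}

\ssec{Proof of Theorem \ref{t:simple}}

By Theorem \ref{t:inputs}(d), we may assume that $G$ is not of type $A$. By Proposition \ref{p:boundary}(a) and Theorem \ref{t:inputs}(b), we may assume that $g\geq2$.

\sssec{Step 0: a boundary point}

Let $\CU$ be a connected component of $\LS_\cG^\irred$, and let $n$ be the rank of the vector bundle $\CA_G|_\CU$. By Theorem \ref{t:inputs}(b), it suffices to show that $\CC_G|_\CU=0$.

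\medskip

Choose a smooth surjection $S\to\LS_\cG$ from an affine scheme of finite type, and let $j:U\hookrightarrow S$ be the preimage of $\CU$. By Proposition \ref{p:boundary}(b), $\CU$ is not closed in $\LS_\cG$. So $\overline U-U$ is non-empty, and it lies over the reducible locus. Let $z$ be the generic point of one of its irreducible components. By Proposition \ref{p:boundary}(c) and Theorem \ref{t:LS}(b),
$$d:=\dim\CO_{\overline U,z}\geq2.$$

\sssec{Step 1: the rank is not zero}

Choose a discrete valuation ring $R$, with fraction field $K$, and a map $\Spec R\to S$ that sends the closed point to $z$ and the generic point into $U$. By Theorem \ref{t:inputs}(b) and base change, the pullback of $\CC_G$ to $\Spec R$ is the direct image of its generic fiber.

\medskip

If $n=0$, this fiber is $K[1]$. The boundary map $\CC_G[-1]\to\CO$ then gives an $R$-linear map $K\to R$ that becomes invertible over $K$. But $\Hom_R(K,R)=0$. Hence $n\geq1$.

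\sssec{Step 2: the rank is one}

The unit of a non-zero algebra is non-zero, so $u_G$ is injective on the fibers over $U$. Thus $\CE:=\CC_G|_U$ is a vector bundle of rank $n-1$. By Theorem \ref{t:inputs}(b), its derived direct image $j_*\CE$ is a direct summand of $\CC_G|_S$. The latter is connective by Theorem \ref{t:connective}, so
\begin{equation} \label{e:vanishing}
R^ij_*\CE=0\quad\text{for all }i>0.
\end{equation}

Suppose that $\CE\neq0$, and extend it to a coherent sheaf $\overline\CE$ on $S$ with support $\overline U$. In $\Spec\CO_{S,z}$, the only point of this support outside $U$ is the closed point. Since $d\geq2$, we get
$$(R^{d-1}j_*\CE)_z\simeq H^d_{\mathfrak m_z}(\overline\CE_z).$$
The right-hand side is the top local cohomology of a finitely generated module of dimension $d$. It is non-zero by Grothendieck's theorem \cite[Theorem 3.5.7]{BH}. This contradicts \eqref{e:vanishing}, so $\CE=0$.

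\qed[Theorem \ref{t:simple}]

\section{Whittaker coefficients of families of eigensheaves} \label{s:families}

In this section we prove Theorem \ref{t:connective}. The group $G$ is arbitrary, and we drop it from the notation.

\ssec{A t-structure on families of eigensheaves} \label{ss:tstr}

\sssec{}

Let $\pi:S=\Spec R\to\LS_\cG$ be a map from an affine derived scheme. It is an affine morphism. Set
$$\bT_S:=\QCoh(S)\underset{\QCoh(\LS_\cG)}\otimes\bT.$$
This is the category of modules for the monad $\pi_*\CO_S\otimes(-)$ on $\bT$. Let $\on{oblv}:\bT_S\to\bT$ be the forgetful functor.

\medskip

Base change of the adjunction that defines $\sL$ gives an object $\CP_S\in\bT_S$ and an adjunction
$$(-)\otimes\CP_S:\QCoh(S)\rightleftarrows\bT_S:\sL_S.$$
By construction,
\begin{equation} \label{e:LS}
\sL_S(\CP_S)\simeq\pi^*\CA\qquad\text{and}\qquad\Gamma(S,\sL_S(\CF))\simeq\sfc(\on{oblv}\CF).
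\end{equation}

\begin{prop} \label{p:tstr}
There is a t-structure on $\bT_S$ for which $\on{oblv}$ is t-exact.
\end{prop}

For the proof we need a lemma. For a scheme-theoretic point $y$ of a smooth variety $Y$, let $y^!:\Dmod(Y)\to\Vect$ be the derived fiber at $y$ of the $\CO$-module underlying a left D-module. Equivalently, this is the $!$-fiber at the tautological rational point of $Y_{k(y)}$.

\begin{lem} \label{l:Cousin}
The functor $\CdR(Y,-):\Dmod(Y)\to\Vect$ has a finite filtration whose graded pieces are direct sums of functors $y^![i]$ with $i\geq0$.
\end{lem}

\begin{proof}
Filter a D-module $M$ by dimension of support. The $e$-th graded piece is the sum, over the points $y$ with $e$-dimensional closure, of the objects $\on{colim}_Z\,(i_Z)_*i_Z^!M$. Here $i_Z:Z\to Y$ runs over the smooth affine dense open subsets of the closure of $y$.

\medskip

Compute each $\CdR(Z,i_Z^!M)$ by the de Rham complex, and pass to the colimit. The result has a finite filtration with graded pieces
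$$\Omega^a_{k(y)/k}\underset{k(y)}\otimes y^!M\,[2e-a],\qquad0\leq a\leq e.$$
Both filtrations are functorial in $M$.
\end{proof}

\sssec{Proof of Proposition \ref{p:tstr}}

We first show that the monad is right t-exact. Put $V:=\Gspec(\pi_*\CO_S)$. By Sect.~\ref{sss:spectral}, the fiber $V_y$ at $y\in X^I(K)$ is the algebra of functions on a $\cG^m_K$-torsor over $S_K$. This torsor is affine, so $V_y$ is connective.

\medskip

Let $\CF\in\bD^{\leq0}$. By Sect.~\ref{sss:Ran} and Theorem \ref{t:FR}(b) for $X_K$, every fiber $y^!H_{V_I}(\CF)$ has connective image in $\bT$. The subcategory $\bT^{\leq0}$ is closed under colimits and extensions. So Lemma \ref{l:Cousin}, tensored with $\bT$, shows that $\CdR(X^I,H_{V_I}(\CF))$ has connective image in $\bT$. By \eqref{e:Ran} and \eqref{e:spectral}, so does $\pi_*\CO_S\otimes\CF$. Since $\bT^{\leq0}=q(\bD^{\leq0})$, the monad is right t-exact.

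\medskip

Now let $\bT_S^{\leq0}$ be generated, under colimits and extensions, by the free modules on objects of $\bT^{\leq0}$. This defines a t-structure. The functor $\on{oblv}$ is left t-exact by adjunction, and right t-exact by what we have just shown.

\qed[Proposition \ref{p:tstr}]

\ssec{The exactness theorem}

\begin{thm} \label{t:exact}
If the ring $H^0(R)$ is Noetherian, then $\sL_S:\bT_S\to\QCoh(S)$ is t-exact.
\end{thm}

The two halves of this theorem are proved in Sects.~\ref{ss:right} and \ref{ss:left}. We first draw the conclusion that we need.

\sssec{Proof of Theorem \ref{t:connective}}

Let $\pi:S\to\LS_\cG$ be a smooth affine cover. For $\CF\in\bT_S^{>0}$, left t-exactness gives
$$\Hom(\CP_S,\CF)=H^0(S,\sL_S(\CF))=0.$$
So $\CP_S$ is connective. By right t-exactness, $\pi^*\CA\simeq\sL_S(\CP_S)$ is connective as well.

\qed[Theorem \ref{t:connective}]

\ssec{Right t-exactness} \label{ss:right}

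\sssec{}

Choose a dominant coweight $\lambda$ whose pairing with every simple root exceeds $2g-2$. The line bundles attached to $\rho(\omega_X)(-\lambda\cdot x)$ by the positive roots then have negative degree, and hence no sections. Filtering the unipotent radical of $B$ by height, we see that $Y_\lambda$ is a tower of torsors under vector spaces. In particular, it is a smooth \emph{affine scheme}.

\medskip

It follows that $\sfc_\lambda$ is right t-exact on all of $\bD$. Indeed, consider the three operations in \eqref{e:coeff}. The functor $p^![\dim\Bun_G-\dim Y_\lambda]$ is the derived pullback of the underlying $\CO$-modules, so it is right t-exact. Tensoring with $\psi^!\exp$ is t-exact. Finally, de Rham cohomology of an affine scheme is right t-exact.

\sssec{}

Let $\CF\in\bT_S^{\leq0}$, and write $\on{oblv}\CF=q(\CF')$ with $\CF'\in\bD^{\leq0}$. By linearity of $\sL_S$, \eqref{e:LS} and \eqref{e:CS},
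$$\Gamma\bigl(S,\pi^*\CE_\lambda\otimes\sL_S(\CF)\bigr)\simeq\sfc(\CE_\lambda\otimes\CF')\simeq\sfc_\lambda(\CF'),$$
which is connective. Since $S$ is affine and $\pi^*\CE_\lambda$ is a vector bundle of positive rank, $\sL_S(\CF)$ is connective.

\ssec{Left t-exactness} \label{ss:left}

Let $\CF\in\bT_S^{\geq0}$. We must show that the $R$-module $M:=\Gamma(S,\sL_S(\CF))$ lies in degrees $\geq0$.

\sssec{} \label{sss:field}

Suppose first that $R=K$ is an algebraically closed field. The left adjoint of $q$ is $\QCoh(\LS_\cG)$-linear, so it lifts $\CF$ to a Hecke eigensheaf $\CF'$ on $\Bun_{G,K}$. By Sect.~\ref{sss:nilp}, $\CF'$ has nilpotent singular support, and so do its truncations.

\medskip

Since $q$ is t-exact, $\tau^{<0}\CF'$ is anti-tempered, and so is killed by $\sfc$. Hence $M\simeq\sfc(\tau^{\geq0}\CF')$. This lies in degrees $\geq0$ by Theorem \ref{t:FR}(c) for $X_K$.

\sssec{}

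In general, $M$ is at least bounded below. Indeed, by \eqref{e:LS} it is the complex of maps from $\CP$ to an object of $\bD^{\geq0}$, and the compact object $\CP$ is bounded above.

\medskip

Assume that $M\neq0$, and let $H^a(M)$ be its lowest non-zero cohomology. Choose an associated prime $\mathfrak p$ of this module over the Noetherian ring $H^0(R)$. Put $R':=H^0(R)/\mathfrak p$, and let $K$ be an algebraic closure of the fraction field of $R'$. Then
\begin{equation} \label{e:associated}
H^a\bigl(\on{RHom}_R(R',M)\otimes_{R'}K\bigr)=\Hom_{H^0(R)}(R',H^a(M))\otimes_{R'}K\neq0.
\end{equation}

\sssec{}

Let $i:S'=\Spec R'\to S$ be the embedding. The functor $i_*:\bT_{S'}\to\bT_S$ commutes with the forgetful functors to $\bT$, so it is continuous and t-exact. Its right adjoint $i^!$ is therefore left t-exact. Passing to right adjoints in the isomorphism $i_*((-)\otimes\CP_{S'})\simeq i_*(-)\otimes\CP_S$, we obtain $\sL_{S'}\circ i^!\simeq i^!\circ\sL_S$.

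\medskip

Consider the object
$$\CF'':=i^!\CF\otimes_{R'}K\in\bT_{\Spec K}.$$
It lies in degrees $\geq0$, because the flat $R'$-module $K$ is a filtered colimit of finite free modules. Moreover,
$$\sL_{\Spec K}(\CF'')\simeq\on{RHom}_R(R',M)\otimes_{R'}K.$$
By Sect.~\ref{sss:field}, this complex lies in degrees $\geq0$. So \eqref{e:associated} forces $a\geq0$.

\qed[Theorem \ref{t:exact}]

\section{The reducible locus} \label{s:boundary}

It remains to prove Proposition \ref{p:boundary}. By Sect.~\ref{sss:RH}, we may work with homomorphisms from $\Pi:=\pi_1(X)$ to the complex group $H:=\cG$. Recall that $H$ is simple, adjoint and not of type $A$. Let $\mathfrak h$ be its Lie algebra.

\ssec{Proof of point (a)}

This is a result of \cite{KS} and \cite[Proposition 4.1.1]{BFM}. We include the short argument.

\sssec{}

Suppose that $a,b\in H$ commute and lie in no common proper parabolic subgroup. The stabilizer of a non-zero element of $\mathfrak h$ lies in a proper parabolic, by the Jordan decomposition and the Jacobson-Morozov theorem. So $a$ and $b$ have no common non-zero fixed vector in $\mathfrak h$. Their joint centralizer is therefore finite, and it contains both of them. Thus $a$ and $b$ have finite order.

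\medskip

The element $b$ acts on the reductive Lie algebra $\mathfrak h^a$ with no non-zero fixed vector. A finite order automorphism of a non-zero semi-simple Lie algebra always has such a vector. Hence $\mathfrak h^a$ is the Lie algebra of a maximal torus $T_H$ containing $a$. The element $b$ normalizes $T_H$, and its image $w$ in the Weyl group does not have $1$ as an eigenvalue.

\sssec{}

Write $a=\exp(2\pi iv)$ for a real coweight $v$. Since $a$ is regular, $v$ lies in the interior of an alcove. Since $w$ fixes $a$, the difference $\mu:=w(v)-v$ is an integral coweight.

\medskip

The affine isometry $v'\mapsto w(v')-\mu$ permutes the alcoves, and $v$ is its only fixed point. So it preserves the alcove of $v$. It permutes the vertices of this alcove transitively, since the barycenters of two different orbits would be two different fixed points.

\medskip

Thus the affine Coxeter graph of $H$ has a vertex-transitive automorphism. Outside type $A$ this graph is a tree with at least three vertices, and we have a contradiction. \qed

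\ssec{Proof of point (b)}

Let $\widetilde H$ be the simply-connected cover of $H$, with a maximal torus $\widetilde T$, and let $\dot w\in\widetilde H$ lift a Coxeter element. The map $t\mapsto[\dot w,t]$ is an isogeny of $\widetilde T$. So every $\zeta\in\pi_1(H)=Z_{\widetilde H}$ has the form $[\dot w,t]$.

\medskip

Define $\Pi\to H$ by sending the first pair of standard generators to the images of $\dot w$ and $t$, and the other generators to $1$. By point (a), this homomorphism is reducible. The obstruction to lifting it to $\widetilde H$ is $\zeta$.

\medskip

The obstruction is locally constant, so we have found reducible points in $|\pi_1(H)|$ different connected components. By Theorem \ref{t:LS}(a), there are no other components. \qed

\ssec{Proof of point (c)}

\sssec{}

Let $P\subset H$ be a maximal proper parabolic subgroup. Let $l$ and $n$ be the dimensions of its Levi quotient and of its unipotent radical, so that $\dim H=l+2n$. The radical of $P$ has dimension $n+1$, and the quotient $P'$ of $P$ by its radical is semi-simple of dimension $l-1$.

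\medskip

By Theorem \ref{t:LS}(b), the varieties $\Hom(\Pi,H)$ and $\Hom(\Pi,P')$ have pure dimensions $(2g-1)(l+2n)$ and $(2g-1)(l-1)$. Since $\Pi$ has $2g$ generators, the fibers of $\Hom(\Pi,P)\to\Hom(\Pi,P')$ have dimension at most $2g(n+1)$. The conjugates of $P$ form a variety of dimension $n$. So the homomorphisms that land in a conjugate of $P$ have codimension at least
$$(2g-1)(l+2n)-(2g-1)(l-1)-2g(n+1)-n=(2g-3)n-1\geq n-1.$$

\sssec{}

It remains to see that $n\geq3$. Every connected subdiagram of the Dynkin diagram that contains the vertex defining $P$ gives a root of the unipotent radical, namely the sum of its simple roots. So $n$ is at least the rank of $H$. In rank $2$, we have $n=3$ for $B_2$ and $n=5$ for $G_2$.

\qed[Proposition \ref{p:boundary}]

\end{document}
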